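\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ddd}{\overrightarrow{\Delta}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}

\title{\textbf{Riesz transforms on Riemannian manifolds and the failure of the Kato square root property}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Let $M$ be a complete Riemannian manifold and let $L=d^*Ad$, where $A$ is bounded and uniformly elliptic. We prove that the Riesz transform $dL^{-\frac12}$ need not be bounded on $L^2$, and that the domain of $L^{\frac12}$ need not be $W^{1,2}(M)$. Thus the Kato square root property fails on complete manifolds. Our examples are conformal metrics on $\R^2$, with $A$ real, smooth and arbitrarily close to the identity. On one explicit such surface, the heat semigroup of the Hodge-de Rham Laplacian satisfies no $L^2$ maximal inequality, and the Riesz transform $d\Delta^{-\frac12}$ is a discontinuous function of the metric. We also disprove the Kato square root property for the Neumann problem on bounded Euclidean domains, with complex scalar coefficients in every dimension $d\ge2$ and with constant real coefficients in every dimension $d\ge3$.

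\section{Introduction and main results}

Let $(M,g)$ be a complete non-compact Riemannian manifold. We write $\rho$ for its distance, $v(x,r)$ for the volume of its balls, $\Delta=d^*d$ for the Laplacian on functions, $p_t$ for its heat kernel and $\ddd$ for the Hodge-de Rham Laplacian on $1$-forms. The identity $\|df\|_2=\|\Delta^{\frac12}f\|_2$ makes the Riesz transform $d\Delta^{-\frac12}$ bounded on $L^2$, whatever the geometry. The $L^p$ theory starts from this fact.

In 1999, Coulhon and Duong \cite{CD} obtained boundedness on $L^p$, $1<p\le2$, under the assumptions
\begin{equation}\tag{D}
v(x,2r)\le Cv(x,r),
\end{equation}
\begin{equation}\tag{G}
p_t(x,y)\le Cv(x,\sqrt t)^{-1}e^{-c\rho(x,y)^2/t}.
\end{equation}
Following the work of Assaad and Ouhabaz \cite{AO} on Schr\"odinger operators, Magniez \cite{Ma} treated $\ddd=H-R_-$ as a perturbation of $H=\nabla^*\nabla+R_+$, where $R_\pm$ are the positive and negative parts of the Ricci curvature. His hypothesis is that the perturbation is small in the sense of forms: for some $\epsilon<1$,
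\begin{equation}\tag{S-C}
(R_-\omega,\omega)\le\epsilon(H\omega,\omega),\qquad \omega\in C_0^\infty(\Lambda^1T^*M).
\end{equation}
Under (D), (G) and (S-C), he proved $L^p$ bounds for $e^{-t\ddd}$ and for the Riesz transforms of $\ddd$, and deduced that $d\Delta^{-\frac12}$ is bounded for some $p>2$.

In 2026 it turned out that part of this theory needs no geometry. Using the obstacle method of Ouyang, Spector and Stockdale \cite{OSS}, Chen, Jiang, Li and Li \cite{CJLL} proved that $d\Delta^{-\frac12}$ is bounded on $L^p$, $1<p\le2$, on every complete manifold. Ouhabaz \cite{Ou} extended the method to magnetic Schr\"odinger operators and to rough domains. It is natural to ask whether geometry can also be dispensed with for the semigroup on forms, and for form-small perturbations that are not symmetric.

For the latter, the case $p=2$ is already the main difficulty. Let $X$ be a Riemannian manifold or an open subset of $\R^d$. Let $A$ be a bounded measurable field of complex endomorphisms of the cotangent bundle with $\operatorname{Re}\langle A\xi,\xi\rangle\ge\nu|\xi|^2$ for some $\nu>0$. Let $L$ be the operator associated with the form
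\[
\mathfrak a(u,w)=(A\,du,dw),\qquad u,w\in W^{1,2}(X).
\]
On an open set this is the Neumann realization of $-\operatorname{div}A\nabla$. The Kato square root problem asks whether
\[
\cD(L^{\frac12})=W^{1,2}(X),\qquad\text{or, in homogeneous form, whether}\qquad \|df\|_2\simeq\|L^{\frac12}f\|_2 .
\]

The problem goes back to Kato \cite{Ka} and Lions \cite{Li}. In 1972, McIntosh \cite{Mc} gave a counterexample for abstract sectorial forms, which left the case of differential operators open. In 2002, Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT} gave a positive answer on $\R^d$.

In 2006, Axelsson, Keith and McIntosh \cite{AKM} gave a positive answer on compact manifolds. They also showed that the sign of the Hodge-Dirac operator, and hence $d\Delta^{-\frac12}$, is there a Lipschitz function of the metric for the uniform norm. Complete manifolds were treated by Bandara and McIntosh \cite{BM} and by Auscher, Morris and Ros\'en \cite{AMR}, under bounds on the Ricci curvature and the injectivity radius.

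On open sets, the answer is positive for Lipschitz domains by Auscher and Tchamitchian \cite{AT}, and for locally uniform domains by Bechtel, Egert and Haller-Dintelmann \cite{BEH}. As far as we know, no manifold and no open set was known on which the property fails.

In this article we show that the answer is negative in general. For a smooth function $m>0$ on $\R^2$, consider the metric $m\,(dx^2+dy^2)$. For $\beta\in\R$, let $L_\beta$ be the operator with coefficients
\[
A=\begin{pmatrix}1&\beta\tanh y\\-\beta\tanh y&1\end{pmatrix},\qquad\text{so that}\qquad L_\beta=\Delta+\frac{\beta}{m\cosh^2y}\,\partial_x .
\]
The perturbation is a smooth divergence-free vector field, and its form is bounded by $|\beta|\,\|du\|_2\|dw\|_2$. We denote by $M_0$ the complete surface given by
\[
m_0(x,y)=1+e^{-y^2}\cosh x .
\]

\begin{thm}\label{main1}
\begin{enumerate}
\item[(i)] On $M_0$, for every $\beta\ne0$, both inequalities
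\[
\|df\|_2\le C\|L_\beta^{\frac12}f\|_2,\qquad \|L_\beta^{\frac12}f\|_2\le C\|df\|_2\qquad(f\in\cD(L_\beta))
\]
are false. In particular, $dL_\beta^{-\frac12}$ is unbounded on $L^2$.
\item[(ii)] There is a smooth complete metric $m_1(dx^2+dy^2)$ on $\R^2$ such that, for every $\beta\ne0$, neither of the spaces $\cD(L_\beta^{\frac12})$ and $W^{1,2}$ contains the other.
\end{enumerate}
\end{thm}

The same surface gives counterexamples for the self-adjoint operators $\ddd$ and $\Delta$.

\begin{thm}\label{main2}
Let $g$ be the metric of $M_0$.
\begin{enumerate}
\item[(i)] The maximal operator $\omega\mapsto\sup_{t>0}|e^{-t\ddd}\omega|$ is not bounded from $L^2(\Lambda^1T^*M_0)$ to $L^2(M_0)$.
\item[(ii)] For every $\kappa>1$ there is a smooth metric $g'$, with the same volume form as $g$, such that
\[
\kappa^{-1}g\le g'\le\kappa g\qquad\text{and}\qquad\|d\Delta_{g'}^{-\frac12}-d\Delta_g^{-\frac12}\|_{2-2}\ge\tfrac13 .
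\]
Here the norms are those defined by $g$.
\end{enumerate}
\end{thm}

On functions, the maximal inequality holds on every manifold by Stein's theorem \cite{St}. On $1$-forms, it holds under (S-C) alone (Proposition \ref{positive}), and (i) shows that this hypothesis cannot be dropped.

Our last result concerns Euclidean domains. We set $A_\beta=\left(\begin{smallmatrix}1&\beta\\-\beta&1\end{smallmatrix}\right)$.

\begin{thm}\label{main3}
In each of the following cases, neither of the spaces $\cD(L^{\frac12})$ and $W^{1,2}(\Omega)$ contains the other.
\begin{enumerate}
\item[(i)] $d\ge3$, $\Omega\subset\R^d$ is a suitable bounded domain, and $A$ is the constant real matrix $A_\beta\oplus I_{d-2}$, for any $\beta\neq0$.
\item[(ii)] $d\ge2$, $\delta\in(0,\frac\pi2)$ is arbitrary, $\Omega\subset\R^d$ is a suitable bounded domain, and $A=aI$ for a suitable function $a:\Omega\to\{1,e^{i\delta},e^{-i\delta}\}$.
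\end{enumerate}
\end{thm}

In case (i), $L$ is simply the Laplacian with an oblique boundary condition. Our examples do not cover the pure Dirichlet problem, or real coefficients on planar domains. We also do not know whether (D) and (G) imply the square root property.

Let us describe the idea. The square root property forces the curve $\lambda\mapsto(L+\lambda)^{-1}F$ to have bounded quadratic variation in the energy norm. On $M_0$, the region where $\lambda m_0$ is large acts like a slit carrying a Dirichlet condition, and the tip of this slit moves with $\lambda$. The drift changes the singularity at the tip from $r^{1/2}$ to $r^\alpha$ with $\alpha<\frac12$. After rescaling, the curve becomes a snowflake of exponent $\alpha$, whose quadratic variation is infinite.

Several ingredients have precedents. Widely separated scales, which produce a triangular truncation, underlie McIntosh's example \cite{Mc}. The matrix with antisymmetric part $\beta\operatorname{sgn}y$ was used by Kenig, Koch, Pipher and Toro \cite{KKPT}, and singular quasiconformal maps by Caffarelli, Fabes and Kenig \cite{CFK}, in the study of elliptic measure. Thin domains that imitate a weighted graph are classical; see Colin de Verdi\`ere \cite{CdV}.

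Section 2 contains the necessary condition for the square root property. In Section 3 we solve the limiting problem in a half-plane. Theorems \ref{main1} and \ref{main2} are proved in Section 4, and Theorem \ref{main3} in Section 5.

\section{Preliminaries}

Let $X$, $A$ and $L$ be as in the introduction. We put $V=W^{1,2}(X)$ and
\[
[f]_\lambda=\big(\|df\|_2^2+\lambda\|f\|_2^2\big)^{\frac12},\qquad\lambda\ge0 .
\]
We use the following standard facts \cite{Ha,Kb}. The operator $L$ is maximal accretive. Its domain is dense in $V$ and is a core for $L^{\frac12}$. We have $\cD((L+1)^{\frac12})=\cD(L^{\frac12})$ and $(L^{\frac12})^*=(L^*)^{\frac12}$. Finally, von Neumann's inequality
\begin{equation}\label{vN}
\|\Phi(L)\|_{2-2}\le\sup_{\operatorname{Re}z\ge0}|\Phi(z)|
\end{equation}
holds for every rational function $\Phi$ that is bounded on the right half-plane.

For $\eta\in\{0,1\}$ we consider the two inequalities
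\begin{equation}\label{R1}
[f]_\eta\le C\|(L+\eta)^{\frac12}f\|_2,\qquad f\in\cD(L),
\end{equation}
\begin{equation}\label{R2}
\|(L+\eta)^{\frac12}f\|_2\le C[f]_\eta,\qquad f\in\cD(L).
\end{equation}
By density, \eqref{R2} implies that $V\subset\cD(L^{\frac12})$ and extends to all $f\in V$. If both inequalities hold, both extend to $V$. For $\eta=1$, the closed graph theorem shows that $\cD(L^{\frac12})\subset V$ implies \eqref{R1}, and that $V\subset\cD(L^{\frac12})$ implies \eqref{R2}.

The next lemma is the usual duality argument.

\begin{lem}\label{sym}
Suppose that $L+\eta$ is injective. Suppose also that $L^*=JLJ^{-1}$ for a unitary or antiunitary operator $J$ that preserves $V$ and $[\,\cdot\,]_\eta$. Then \eqref{R1} and \eqref{R2} are equivalent.
\end{lem}

\begin{proof}
Put $T=L+\eta$. Each inequality holds for $T$ if and only if it holds for $T^*$. Assume \eqref{R1}. For $f\in\cD(T)$ and $h\in\cD(T^*)$,
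\[
|(T^{\frac12}f,T^{*\frac12}h)|=|\mathfrak a(f,h)+\eta(f,h)|\le C[f]_\eta\|T^{*\frac12}h\|_2 .
\]
The vectors $T^{*\frac12}h$ are dense, so \eqref{R2} follows. Conversely, \eqref{R2} gives
\[
[f]_\eta^2\le C\operatorname{Re}(T^{\frac12}f,T^{*\frac12}f)\le C\|T^{\frac12}f\|_2[f]_\eta .\qedhere
\]
\end{proof}

Given $\lambda>0$ and a $1$-form $\Theta\in L^2$, let $u_\lambda\in V$ be the solution of
\begin{equation}\label{eq}
\mathfrak a(u_\lambda,w)+\lambda(u_\lambda,w)=(\Theta,dw),\qquad w\in V.
\end{equation}
We set $S_\lambda\Theta=du_\lambda$. Taking $w=u_\lambda$ gives
\begin{equation}\label{energy}
[u_\lambda]_\lambda\le C_\nu\|\Theta\|_2 .
\end{equation}

\begin{prop}\label{crit}
Suppose that \eqref{R1} and \eqref{R2} hold. There is a constant $C$ such that, for all $n$, all $\eta<\lambda_0<\dots<\lambda_n$ and all $|c_k|\le1$,
\begin{equation}\label{uncond}
\Big\|\sum_{k=1}^nc_k(S_{\lambda_{k-1}}-S_{\lambda_k})\Big\|_{2-2}\le C .
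\end{equation}
Consequently, for every $\Theta\in L^2$,
\begin{equation}\label{QV}
\sum_{k=1}^n\|S_{\lambda_{k-1}}\Theta-S_{\lambda_k}\Theta\|_2^2\le C^2\|\Theta\|_2^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $f=u_{\lambda_0}$. By \eqref{eq}, $u_\lambda=f-(\lambda-\lambda_0)(L+\lambda)^{-1}f$. Hence $\sum c_k(u_{\lambda_{k-1}}-u_{\lambda_k})=\Phi(L)f$, where
\[
\Phi(z)=\sum_kc_k\Big(\frac{z+\lambda_0}{z+\lambda_{k-1}}-\frac{z+\lambda_0}{z+\lambda_k}\Big).
\]
For $\operatorname{Re}z\ge0$ and $\zeta=z+\lambda_0$, we have
\begin{equation}\label{pi2}
|\Phi(z)|\le\int_0^\infty\frac{|\zeta|}{|\zeta+s|^2}\,ds\le\frac\pi2 .
\end{equation}
Since $\Phi(L)$ commutes with $(L+\eta)^{\frac12}$, we obtain from \eqref{vN}, \eqref{R1}, \eqref{R2} and \eqref{energy} that
\[
[\Phi(L)f]_\eta\le C[f]_\eta\le C\|\Theta\|_2 .
\]
This proves \eqref{uncond}. Averaging over all choices $c_k=\pm1$ gives \eqref{QV}.
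\end{proof}

\section{$L^2$ theory of a mixed problem in the half-plane}

In this section all functions are real. Let $P=\{z=x+iy:y>0\}$ and $\Sigma_t=[t,\infty)\times\{0\}$. We denote by $\cH_t$ the space of functions $u$ that are in $W^{1,2}$ on bounded open subsets of $P$, satisfy $\nabla u\in L^2(P)$, and have zero trace on $\Sigma_t$. These spaces increase with $t$.

The Poincar\'e inequality on half-circles centred at $t$ gives
\[
\int_P\frac{u^2}{|z-t|^2}\le4\int_P|\nabla u|^2,\qquad u\in\cH_t .
\]
Thus $\cH_t$ is a Hilbert space for the norm $\|\nabla u\|_2$. The same inequality allows us to cut $u$ off near $t$ and near infinity. It follows that $C_0^\infty(\overline P\setminus\Sigma_t)$ is dense in $\cH_t$.

Let $A$ be a real, bounded, uniformly elliptic matrix field on $P$. For $\Theta\in L^2(P;\R^2)$ we set $G_t^A\Theta=\nabla u$, where $u\in\cH_t$ is the unique solution of
\[
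\int_PA\nabla u\cdot\nabla w=\int_P\Theta\cdot\nabla w,\qquad w\in\cH_t .
\]

\begin{prop}\label{model}
Let $\beta\ge0$ and $\alpha=\frac12-\frac1\pi\arctan\beta$. Put $U_t(z)=\operatorname{Im}(z-t)^\alpha$, with the argument taken in $[0,\pi]$. Then $\Theta_\beta=A_\beta\nabla(U_1-U_0)$ belongs to $L^2$, and for $s,t\in[0,1]$,
\[
G_t^{A_\beta}\Theta_\beta=\nabla(U_t-U_0),\qquad\|\nabla(U_t-U_s)\|_2^2=c_\beta|t-s|^{2\alpha},
\]
where $c_\beta>0$.
\end{prop}

\begin{proof}
We have $|\nabla U_t|=\alpha|z-t|^{\alpha-1}$, and $|\nabla(U_t-U_s)|=O(|z|^{\alpha-2})$ at infinity. So $U_t-U_s$ has finite energy. The formula for its energy follows by translation and scaling.

The function $U_t$ is harmonic and vanishes on $\Sigma_t$. On the half-line $x<t$, $y=0$,
\[
\partial_yU_t-\beta\partial_xU_t=-\alpha|x-t|^{\alpha-1}(\cos\pi\alpha-\beta\sin\pi\alpha)=0 .
\]
For $w\in C_0^\infty(\overline P\setminus\Sigma_t)$, Green's formula therefore gives
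\[
\int_PA_\beta\nabla U_t\cdot\nabla w=-\int_\R(\partial_yU_t-\beta\partial_xU_t)\,w\,dx=0 .
\]
The same holds for $U_1$, because $\Sigma_1\subset\Sigma_t$. By density, $\int_PA_\beta\nabla(U_1-U_t)\cdot\nabla w=0$ for all $w\in\cH_t$. Since $U_t-U_0\in\cH_t$, this function is the required solution.
\end{proof}

In particular, if $\beta>0$, then $\alpha<\frac12$ and
\begin{equation}\label{snow}
\sum_{k=1}^n\big\|G^{A_\beta}_{k/n}\Theta_\beta-G^{A_\beta}_{(k-1)/n}\Theta_\beta\big\|_2^2=c_\beta\,n^{1-2\alpha}\longrightarrow\infty .
\end{equation}
The following lemma will be used to compare \eqref{snow} with \eqref{QV}. We write $P_j=(-j,j)\times(0,j)$.

\begin{lem}\label{limit}
Let $v_j\in W^{1,2}(P_j)$, with $\|\nabla v_j\|_{L^2(P_j)}$ bounded. Suppose that
\begin{enumerate}
\item[(a)] $v_j(\cdot,0)\to0$ in $L^2(I)$ for every compact interval $I\subset(t,\infty)$;
\item[(b)] $\int A\nabla v_j\cdot\nabla w\to\int\Theta\cdot\nabla w$ for every $w\in C_0^\infty(\overline P\setminus\Sigma_t)$.
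\end{enumerate}
Then $\chi_{P_j}\nabla v_j\to G_t^A\Theta$ weakly in $L^2(P)$.
\end{lem}

\begin{proof}
By (a) and the Poincar\'e inequality, $(v_j)$ is bounded in $W^{1,2}(P_k)$ for each $k$. Any weak limit point has finite energy, and it has zero trace on $\Sigma_t$ by (a). By (b) and density, it solves the equation defining $G_t^A\Theta$. Uniqueness concludes the proof.
\end{proof}

The last result of this section is needed only for Theorem \ref{main2}(ii). If $E$ is a finite union of disjoint intervals $(s_i,t_i)$, we set $G^A(E)=\sum_i(G^A_{t_i}-G^A_{s_i})$.

\begin{prop}\label{qc}
For every $\kappa>1$ there are a measurable field $B$ of symmetric matrices on $P$, with $\det B=1$ and $\kappa^{-1}\le B\le\kappa$, and a finite union of intervals $E\subset[0,1]$, such that
\[
\|G^B(E)-G^I(E)\|_{2-2}\ge\kappa^{-2}.
\]
\end{prop}

\begin{proof}
We first show that, for fixed $\Theta$,
\begin{equation}\label{ac}
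\|G^I(E)\Theta\|_2\to0\qquad\text{as }|E|\to0 .
\end{equation}
The operators $G^I_t$ form an increasing family of orthogonal projections. Hence $G^I(E)$ is an orthogonal projection, and $\|G^I(E)\Theta\|_2^2$ is the sum of the increments over $E$ of the bounded non-decreasing function $t\mapsto\|G_t^I\Theta\|_2^2$. Therefore
\[
\int_\R\|G^I(E+s)\Theta\|_2^2\,ds\le|E|\,\|\Theta\|_2^2 .
\]
By translation invariance,
\[
\|G^I(E+s)\Theta\|_2\ge\|G^I(E)\Theta\|_2-\|\Theta(\cdot+s)-\Theta\|_2 .
\]
The last term tends to $0$ with $s$, uniformly in $E$, and \eqref{ac} follows.

By a theorem of Beurling and Ahlfors \cite{BA}, there is a $\kappa$-quasiconformal homeomorphism $\Gamma$ of $\overline P$ whose boundary function $h$ is increasing and purely singular. We normalize it by $h(0)=0$ and $h(1)=1$. Let
\[
B=\det(D\Gamma)\,(D\Gamma)^{-1}(D\Gamma)^{-T}.
\]
The map $w\mapsto w\circ\Gamma$ sends $\cH_{h(t)}$ onto $\cH_t$, and it carries the Dirichlet integral to the form with coefficients $B$.

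We apply Proposition \ref{model} with $\beta=0$. Put $f_t=(U_{h(t)}-U_0)\circ\Gamma$ and $\Theta=B\nabla f_1$. Then $\|\Theta\|_2^2\le\kappa c_0$, and for $t\in[0,1]$,
\[
G_t^B\Theta=\nabla f_t,\qquad\int_P\Theta\cdot G_t^B\Theta=\int_PB\nabla f_t\cdot\nabla f_t=c_0h(t).
\]
Since $h$ is singular, we can choose sets $E$ with $|E|\to0$ and $|h(E)|\to1$. By \eqref{ac},
\[
\int_P\Theta\cdot\big(G^B(E)-G^I(E)\big)\Theta\longrightarrow c_0\ge\kappa^{-1}\|\Theta\|_2^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}

For an integer $N\ge10$, let $T_N(x,y)=(N^4+Nx,Ny)$ and $W_N=T_N([-N,N]^2)$. Thus $W_N$ is the square of centre $(N^4,0)$ and side $2N^2$.

We first define the second metric. Choose a smooth function $\theta>0$, even in $x$ and in $y$, that equals $e^{-2N^4}$ on each $W_N$ and equals $1$ outside the concentric doubles of these squares and their mirror images. Set $m_1=\theta m_0$. Between two consecutive doubled squares there is an annulus centred at the origin, of Euclidean width $1$, on which $m_1\ge1$. Hence the metric $m_1(dx^2+dy^2)$ is complete.

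We treat both metrics together. For $t\in[0,1]$ we put
\[
\lambda_N(t)=e^{-N^4-Nt}\quad\text{if }m=m_0,\qquad\lambda_N(t)=e^{N^4-Nt}\quad\text{if }m=m_1 .
\]
In both cases $\lambda_N$ is decreasing, and in the second case $\lambda_N>1$.

In dimension two, the form $\mathfrak a$ and the $L^2$ norm of $1$-forms do not depend on $m$, and they are invariant under $T_N$. Given $\Theta\in L^2(P;\R^2)$, we extend it to a $1$-form on $\R^2$ that is invariant under the reflection $y\mapsto-y$. We denote by $\Theta_N$ the image of this form under $T_N$. Then $\|\Theta_N\|_2=\sqrt2\,\|\Theta\|_2$.

\begin{prop}\label{transfer}
Let $A^{(N)}$ be real coefficient fields on $\R^2$, with uniform bounds and ellipticity constants, whose forms are invariant under $y\mapsto-y$. Suppose that $A^{(N)}\circ T_N\to A$ almost everywhere on $P$. Fix $t\in[0,1]$, and let $u_N$ solve \eqref{eq} with coefficients $A^{(N)}$, data $\Theta_N$ and $\lambda=\lambda_N(t)$. Then $u_N$ is even in $y$, and
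\[
\nabla(u_N\circ T_N)\longrightarrow G_t^A\Theta\qquad\text{weakly in }L^2(P).
\]
\end{prop}

\begin{proof}
Evenness follows from uniqueness. Put $v_N=u_N\circ T_N$ and $q_N=N^2\lambda_N(t)\,m\circ T_N$. By \eqref{energy},
\begin{equation}\label{apriori}
\int_P\big(|\nabla v_N|^2+q_Nv_N^2\big)\le C .
\end{equation}
Testing \eqref{eq} with even functions gives, for $w\in C_0^\infty(\overline P)$,
\begin{equation}\label{resc}
\int_P(A^{(N)}\circ T_N)\nabla v_N\cdot\nabla w+\int_Pq_Nv_Nw=\int_P\Theta\cdot\nabla w .
\end{equation}
For both metrics we have, on $[-N,N]^2$,
\[
q_N=N^2e^{-N^4-Nt}+\frac{N^2}2e^{-N^2y^2}\Big(e^{N(x-t)}+e^{-2N^4-N(x+t)}\Big).
\]
We check the two conditions of Lemma \ref{limit}.

Let $I\subset(t,\infty)$ be a compact interval. For large $N$ we have $q_N\ge N^2/(2e)$ on $Q=I\times(0,1/N)$. By \eqref{apriori},
\[
\int_Iv_N(x,0)^2\,dx\le2N\int_Qv_N^2+\frac2N\int_Q|\partial_yv_N|^2\le\frac CN .
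\]
This is (a).

Now let $w\in C_0^\infty(\overline P\setminus\Sigma_t)$. There is $c>0$ such that each point of the support of $w$ satisfies $x\le t-c$ or $y\ge c$. Hence $q_N\to0$ uniformly on this support. By \eqref{apriori} and the Cauchy-Schwarz inequality, the second integral in \eqref{resc} tends to $0$. Moreover, $(A^{(N)}\circ T_N-A)^T\nabla w\to0$ in $L^2$ by dominated convergence. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The reflection $x\mapsto-x$ is an isometry of both metrics, and it conjugates $L_\beta$ to $L_{-\beta}=L_\beta^*$. So we may assume $\beta>0$. Take $\eta=0$ for $m_0$ and $\eta=1$ for $m_1$. The operator $L_\beta+\eta$ is injective; for $\eta=0$ this is because $M_0$ has infinite volume.

If either assertion of the theorem were false, then \eqref{R1} or \eqref{R2} would hold for the corresponding metric. By Lemma \ref{sym} both would hold, and so would \eqref{QV}.

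The form of $L_\beta$ is invariant under $y\mapsto-y$. After composition with $T_N$, its coefficients converge to $A_\beta$ on $P$, since $\tanh(Ny)\to1$. Fix $n$ and apply \eqref{QV} to $(\Theta_\beta)_N$ and to the values $\lambda_N(k/n)$, $0\le k\le n$. Let $N\to\infty$. Proposition \ref{transfer} and the weak lower semicontinuity of the norm give
\[
c_\beta\,n^{1-2\alpha}\le C^2\|\Theta_\beta\|_2^2
\]
with $C$ independent of $n$. This contradicts \eqref{snow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $R=d\Delta^{-\frac12}$. This is an isometry, and for $A=I$ the spectral theorem gives
\begin{equation}\label{SR}
S_\lambda=R\,\Delta(\Delta+\lambda)^{-1}R^* .
\end{equation}

(i) Put $\omega=RR^*\Theta$. Since $e^{-s\ddd}R=Re^{-s\Delta}$, formula \eqref{SR} becomes
\[
S_\lambda\Theta=\omega-\int_0^\infty\lambda e^{-\lambda s}e^{-s\ddd}\omega\,ds .
\]
A maximal inequality for $e^{-s\ddd}$ would therefore give $\|\max_k|S_{\lambda_k}\Theta|\|_2\le C\|\Theta\|_2$ for every finite family $(\lambda_k)$. The left-hand side is conformally invariant, and it is a continuous convex function of the forms $S_{\lambda_k}\Theta$. So it is weakly lower semicontinuous. Propositions \ref{transfer} and \ref{model}, with $\beta=0$, then show that
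\[
\int_P\max_k|\nabla U_{t_k}-\nabla U_0|^2\le C
\]
for every finite family $(t_k)$ in $[0,1]$. On the square $(0,1)^2$, the field $\nabla U_0$ is square integrable, whereas
\[
\sup_{t\in[0,1]\cap\mathbb Q}|\nabla U_t|^2=\frac1{4y}
\]
is not integrable. This contradicts the monotone convergence theorem.

(ii) We may assume that $\kappa$ is close to $1$. Let $B$ and $E=\bigcup(s_i,t_i)$ be given by Proposition \ref{qc}. By mollifying and cutting off $\log B$, we obtain smooth symmetric fields that have determinant $1$, satisfy the same bounds, equal $I$ outside a compact subset of $P$, and converge to $B$ almost everywhere. We extend the $N$th field by reflection and transport it by $T_N$. Call the result $B_N$.

The metric $g_N$ with matrix $m_0B_N^{-1}$ has the same volume form as $g$ and satisfies $\kappa^{-1}g\le g_N\le\kappa g$. Its Laplacian $\Delta_N$ is the operator with coefficients $B_N$. The operator $R_N=d\Delta_N^{-\frac12}$ has norm at most $\sqrt\kappa$, and \eqref{SR} holds for $B_N$ with $R_N$ and $\Delta_N$ in place of $R$ and $\Delta$. Put
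\[
\Phi_N(z)=\sum_i\Big(\frac z{z+\lambda_N(t_i)}-\frac z{z+\lambda_N(s_i)}\Big).
\]
Proposition \ref{transfer}, applied to $B_N$ and to $I$, gives
\begin{equation}\label{gap}
\liminf_{N\to\infty}\big\|R_N\Phi_N(\Delta_N)R_N^*-R\,\Phi_N(\Delta)R^*\big\|_{2-2}\ge\kappa^{-2}.
\end{equation}

We have $0\le\Phi_N\le1$ on $[0,\infty)$. As in \eqref{pi2}, $|\Phi_N|\le\frac\pi2$ on the right half-plane. For $|\zeta|<(\kappa-1)^{-1}$, the coefficients $I+\zeta(B_N-I)$ are elliptic, and the resolvent of the associated operator is holomorphic in $\zeta$. By \eqref{vN} and the Schwarz lemma,
\[
\|\Phi_N(\Delta_N)-\Phi_N(\Delta)\|_{2-2}\le\pi(\kappa-1).
\]
Hence the norm in \eqref{gap} is at most $(1+\sqrt\kappa)\|R_N-R\|_{2-2}+\pi(\kappa-1)$. If $\kappa$ is close enough to $1$ and $N$ is large, this forces $\|R_N-R\|_{2-2}\ge\frac13$.
\end{proof}

For comparison, we record that sub-criticality restores the maximal inequality. The proof is a standard square function argument. It follows that $M_0$ does not satisfy (S-C).

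\begin{prop}\label{positive}
If a complete manifold satisfies \textup{(S-C)}, then $\|\sup_{t>0}|e^{-t\ddd}\omega|\|_2\le C\|\omega\|_2$.
\end{prop}

\begin{proof}
The domination $|e^{-tH}\omega|\le e^{-t\Delta}|\omega|$ and Stein's theorem \cite{St} give the inequality for $H$. It remains to treat $D_t=e^{-t\ddd}-e^{-tH}$.

As forms, $(1-\epsilon)H\le\ddd\le H$. Hence $D_t$ vanishes on $\ker H$, and
\[
\|D_t\omega\|_2\le C\sqrt t\,\|H^{\frac12}\omega\|_2,\qquad\|D_tH^{\frac12}\omega\|_2\le Ct^{-\frac12}\|\omega\|_2 .
\]
Let $\omega_k$ be the spectral component of $\omega$ for $H$ in $[2^k,2^{k+1})$. Then
\[
\|D_t\omega_k\|_2\le C\min(2^kt,2^{-k}t^{-1})^{\frac12}\|\omega_k\|_2 .
\]
By Schur's test, $\int_0^\infty\|D_t\omega\|_2^2\,\frac{dt}t\le C\|\omega\|_2^2$. The same bound holds for $t\partial_tD_t$ by the spectral theorem. We conclude from the inequality $\sup_t|D_t\omega|^2\le2\int_0^\infty|D_t\omega|\,|\partial_tD_t\omega|\,dt$, first for $\omega\in C_0^\infty$ and then by density.
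\end{proof}

\section{Rough domains and proof of Theorem \ref{main3}}

In both cases we construct a domain on which \eqref{uncond} fails with $\eta=1$ and to which Lemma \ref{sym} applies. It suffices to do this in the lowest dimension. Indeed, on the product of $\Omega$ with a cube, data that do not depend on the new variables give solutions of \eqref{eq} that do not depend on them either.

A dilation of ratio $s$ replaces $\lambda$ by $\lambda/s^2$ in \eqref{eq} and does not change the norms in \eqref{uncond}. So each piece of the domain may be studied at the most convenient scale.

\subsection{Constant real coefficients}

For $j\ge10$ we put
\[
r=\frac1j,\qquad\tau=r^{\frac32},\qquad h(x)=r^{\frac1{4+4x}}\quad(x\ge0),\qquad\lambda(t)=\frac{r^{\frac12}}{h(t)}\quad(0\le t\le1).
\]
Then $r^{\frac14}\le h\le1$, $r^{\frac12}\le\lambda\le r^{\frac14}$ and $\tau=r\lambda(t)h(t)$. If $0\le x<x'$, then $h(x)/h(x')\to0$ as $j\to\infty$.

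For $0\le i<j^2$, let
\[
Q_i=(ir,(i+1)r)\times(0,r),\qquad Q_i'=(ir,(i+\tfrac12)r)\times(0,r).
\]
The $j$th \emph{comb} is the union of the \emph{plate} $P_j\times(0,\tau)$ and the \emph{teeth} $F_i=Q_i'\times(0,h(ir))$. We write $(x,y,z)$ for the coordinates of $\R^3$.

We dilate the $j$th comb by $4^{-j}$ and translate it by $(2^{-j},-j4^{-j},0)$. The resulting combs are pairwise disjoint. The face $\{y=j\}$ of each plate now lies on the boundary of the box $(-1,1)\times(0,1)\times(-1,1)$. Let $\Omega$ be the union of the box, the combs, these open faces, and their images under $x\mapsto-x$. This is a bounded domain.

The reflection $x\mapsto-x$ conjugates $L$ to $L^*$, so Lemma \ref{sym} applies and we may assume $\beta>0$. Suppose that \eqref{QV} holds with $\eta=1$.

We work in the original coordinates of the $j$th comb. The values $\lambda(t)$ are admissible in \eqref{QV}, because $16^j\lambda(t)>1$. As data we take $(\Theta_\beta,0)$ on the plate and $0$ elsewhere. For $t\in[0,1]$, let $u$ be the solution of \eqref{eq} with $\lambda=\lambda(t)$, and let
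\[
v_{j,t}(x,y)=\frac1\tau\int_0^\tau u(x,y,z)\,dz,\qquad(x,y)\in P_j .
\]
By \eqref{energy} and Jensen's inequality,
\begin{equation}\label{combE}
\|\nabla u\|_2^2+\lambda(t)\|u\|_2^2\le C\tau,\qquad\|\nabla v_{j,t}\|_{L^2(P_j)}\le C .
\end{equation}
Jensen's inequality and \eqref{QV} also give
\begin{equation}\label{combQV}
\sum_{k=1}^n\big\|\nabla v_{j,k/n}-\nabla v_{j,(k-1)/n}\big\|_{L^2(P_j)}^2\le C^2\|\Theta_\beta\|_2^2 .
\end{equation}
We claim that $v_{j,t}$ satisfies the conditions of Lemma \ref{limit} with $A=A_\beta$ and $\Theta=\Theta_\beta$. Letting $j\to\infty$ in \eqref{combQV} then contradicts \eqref{snow}, which proves Theorem \ref{main3}(i).

\medskip\noindent\emph{Condition (a).} Write $v=v_{j,t}$. The trace and Poincar\'e inequalities on $Q_i$, and the Poincar\'e inequality in the variable $z$, give
\[
\int_{ir}^{(i+1)r}v(x,0)^2\,dx\le\frac Cr\int_{Q_i'}v^2+Cr\int_{Q_i}|\nabla v|^2,
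\]
\[
\int_{Q_i'}v^2\le\frac2{h(ir)}\int_{F_i}u^2+2h(ir)\int_{F_i}|\partial_zu|^2 .
\]
Fix $t'>t$ and sum over the indices with $ir\ge t'$. By \eqref{combE}, the total is at most
\[
C\Big(\frac\tau{r\lambda(t)h(t')}+\frac\tau r+r\Big)=C\Big(\frac{h(t)}{h(t')}+r^{\frac12}+r\Big)\longrightarrow0 .
\]

\medskip\noindent\emph{Condition (b).} Let $w\in C_0^\infty(\overline P\setminus\Sigma_t)$ and let $j$ be large. The support of $w$ meets $O(1/r)$ of the rectangles $Q_i'$. All of them satisfy $ir\le t'$ for some fixed $t'<t$; there are none if $t=0$.

Define $\tilde w=w(x,y)$ on the plate. On the part of $F_i$ above the plate, put
\[
\tilde w=w_i+\big(w(x,y)-w_i\big)\Big(1-\frac{z-\tau}r\Big)_+,
\]
where $w_i$ is the value of $w$ at the centre of $Q_i'$. Extended by $0$, the function $\tilde w$ belongs to $W^{1,2}(\Omega)$. Its gradient is bounded, and outside the plate it is supported in a set of volume $O(r^2)=o(\tau)$. Furthermore,
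\[
\lambda(t)\|\tilde w\|_2^2\le C\lambda(t)\big(\tau+rh(t')\big)=C\tau\Big(\lambda(t)+\frac{h(t')}{h(t)}\Big)=o(\tau),
\]
where the term containing $t'$ is absent if $t=0$.

We test \eqref{eq} with $\tilde w$ and divide by $\tau$. By \eqref{combE} and the Cauchy-Schwarz inequality, the zero order term and the integral outside the plate tend to $0$. What remains is
\[
\int A_\beta\nabla v_{j,t}\cdot\nabla w=\int\Theta_\beta\cdot\nabla w+o(1).
\]
This proves the claim.\qed

\subsection{Complex coefficients in the plane}

Here the half-plane is replaced by finite electrical networks. Fix $\delta\in(0,\frac\pi2)$. By a \emph{network} we mean a connected simple graph on the vertices $0,\dots,n$ with the following two properties.
\begin{itemize}
\item There are no two edges $\{i,j\}$ and $\{k,l\}$ with $i<k<j<l$.
\item Each edge $e$ carries a number $Y_e\ne0$ whose argument is $0$ or $\pm\delta$.
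\end{itemize}
Let $\partial_eu$ be the increment of $u$ along $e$, and let $\mathcal Y(u,w)=\sum_eY_e\,\partial_eu\,\partial_ew$.

Since $\operatorname{Re}Y_e>0$, for each $k$ there is a unique function $u_k$ vanishing on $\{0,\dots,k\}$ such that $\mathcal Y(u_k,w)=w(n)$ for all $w$ vanishing on $\{0,\dots,k\}$. We put $Z_k=u_k(n)$, so that $Z_n=0$. Taking $w=\overline{u_k}$ shows that $Z_k$ lies in the sector $|\arg z|\le\delta$, and that
\begin{equation}\label{netE}
\cos\delta\sum_e|Y_e|\,|\partial_eu_0|^2\le\operatorname{Re}Z_0 .
\end{equation}
The \emph{length} of the network is $\Lambda=\sum_{k=1}^n|Z_{k-1}-Z_k|$.

\begin{lem}\label{koch}
There are networks with $Z_0=1$ and arbitrarily large length.
\end{lem}

\begin{proof}
We use three operations, whose effect is checked directly from the definition of $u_k$.
\begin{itemize}
\item Multiplying all the $Y_e$ by $c>0$ divides all the $Z_k$ by $c$.
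\item Identifying the last vertex of a network $(Z_k')$ with the first vertex of a network $(Z_k'')$ produces the values $Z_0''+Z_k'$, followed by the values $Z_k''$. So the numbers $Z_0$ add, and so do the lengths.
\item Adding a new edge $\{0,n\}$ with weight $Y$ replaces $Z_k$ by $Z_k/(1+YZ_k)$.
\end{itemize}
A single edge with $Y=1$ has $Z_0=\Lambda=1$. Suppose that we have a network with $Z_0=1$ and length $\Lambda$. Multiply its weights by $j\ge2$ and put $j$ copies in series. The new values are the points $(i+Z_k)/j$, $0\le i<j$.

Now add an edge of weight $e^{\pm i\delta}$ between the end vertices. This applies the map $\phi_\pm(z)=z/(1+e^{\pm i\delta}z)$, which is holomorphic near $[0,1]$. As $j\to\infty$, the length therefore tends to
\[
\Lambda\int_0^1|\phi_\pm'(s)|\,ds\ge\Lambda|\phi_\pm(1)|=\frac\Lambda{2\cos(\delta/2)} .
\]
Finally, put the two networks obtained for the signs $+$ and $-$ in series. The result has $Z_0=\phi_+(1)+\phi_-(1)=1$. For large $j$, its length is at least $\Lambda/\sqrt{\cos(\delta/2)}$. It remains to iterate.
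\end{proof}

We now realize a given network with $Z_0=1$ in the plane. Place its vertices in order on the unit circle. The edges are then chords that do not cross; let $\ell_e$ be their lengths. Fix $0<\sigma_0<\dots<\sigma_{n+1}<\frac12$. For small $\tau>0$, put
\[
r_i=\tau^{\sigma_i},\qquad\lambda_k=\frac\tau{r_kr_{k+1}}\quad(0\le k\le n).
\]
The sequence $(\lambda_k)$ is increasing. As $\tau\to0$,
\begin{equation}\label{scales}
\lambda_k\to0,\qquad\lambda_kr_{k+1}^2=o(\tau),\qquad\tau=o(\lambda_kr_i^2)\quad\text{for }i\le k .
\end{equation}

The \emph{room} $D_i$ is the disc of radius $r_i$ centred at the vertex $i$. The \emph{passage} $F_e$ is the rectangle of width $\tau|Y_e|\ell_e$, with axis along $e$, whose short sides are chords of the two corresponding rooms. For small $\tau$ the rooms are disjoint, the passages are disjoint, and each passage meets only its own two rooms.

Let $\Omega$ be any open set obtained from the rooms and passages by attaching further pieces to $D_0$ only, away from the passages. Put $a=Y_e/|Y_e|$ on $F_e$ and $a=1$ on the rest of the rooms. On the further pieces, $a$ may take any values in $\{1,e^{\pm i\delta}\}$.

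\begin{lem}\label{realize}
There is $\Theta\in L^2(\Omega;\mathbb C^2)$ such that, as $\tau\to0$,
\[
\|\Theta\|_2^2\le\tau\Big(\frac1{\cos\delta}+o(1)\Big),\qquad\int_\Omega\Theta\cdot S_{\lambda_k}\Theta=\tau\big(Z_k+o(1)\big)\quad(0\le k\le n).
\]
The product is bilinear, and the errors do not depend on the attached pieces.
\end{lem}

\begin{proof}
Let $\tilde u_k$ equal $u_k(i)$ on the part of $D_i$ outside the passages, and be affine along each passage, with the values of $u_k$ at its two ends. Since $u_k(0)=0$, we may extend it by $0$ to an element of $W^{1,2}(\Omega)$. Put $\Theta=a\nabla\tilde u_0$. The ratio of width to length of $F_e$ is $\tau|Y_e|(1+o(1))$. So the first estimate follows from \eqref{netE}, and
\begin{equation}\label{pair}
\int_\Omega\Theta\cdot\nabla\tilde u_k=\tau\big(\mathcal Y(u_0,u_k)+o(1)\big)=\tau\big(Z_k+o(1)\big).
\end{equation}

For $w\in W^{1,2}(\Omega)$, let $\hat w(i)$ be the mean of $w$ on $D_i$. By \cite[Lemma 7.16]{GT},
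\[
|w(p)-\hat w(i)|\le C\int_{D_i}\frac{|\nabla w(q)|}{|p-q|}\,dq,\qquad p\in D_i .
\]
We average this over a short side of a passage, which has length comparable to $\tau$. The Cauchy-Schwarz inequality shows that the mean of $w$ on that side differs from $\hat w(i)$ by at most $C|\log\tau|^{\frac12}\|\nabla w\|_2$. The means on the two short sides of a passage differ by at most $C\tau^{-\frac12}\|\nabla w\|_2$. Integrating along the passages, we obtain
\[
\int_\Omega a\nabla(\tilde u_k-\tilde u_0)\cdot\nabla w=\tau\,\mathcal Y(u_k-u_0,\hat w)+o(\sqrt\tau)\|\nabla w\|_2 .
\]

The linear form $\mathcal Y(u_k-u_0,\cdot)$ depends only on the values at the vertices $i\le k$. For these vertices, \eqref{scales} gives
\[
\tau|\hat w(i)|\le\frac\tau{r_i}\|w\|_2=o(\sqrt\tau)\sqrt{\lambda_k}\,\|w\|_2 .
\]
The function $\tilde u_k$ is bounded and is supported in the passages and the rooms $D_i$ with $i>k$. Hence, again by \eqref{scales},
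\[
\lambda_k\|\tilde u_k\|_2^2\le C\lambda_k(\tau+r_{k+1}^2)=o(\tau).
\]
Altogether,
\[
\big|\mathfrak a(\tilde u_k,w)+\lambda_k(\tilde u_k,w)-(\Theta,dw)\big|\le o(\sqrt\tau)\,[w]_{\lambda_k}.
\]
We subtract \eqref{eq} and take $w=\tilde u_k-u_{\lambda_k}$. This yields $\|\nabla\tilde u_k-S_{\lambda_k}\Theta\|_2=o(\sqrt\tau)$, and \eqref{pair} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(ii)]
For each $N\ge1$, Lemma \ref{koch} provides a network with $Z_0=1$ and length at least $2N$. By Lemma \ref{realize}, for $\tau$ small enough,
\[
\sum_{k=1}^n\Big|\int\Theta\cdot(S_{\lambda_{k-1}}-S_{\lambda_k})\Theta\Big|\ge N\cos\delta\,\|\Theta\|_2^2 .
\]
So for suitable unimodular $c_k$, the norm in \eqref{uncond} is at least $N\cos\delta$.

Dilate the $N$th system of rooms and passages by a factor $s_N$ so small that $\lambda_0/s_N^2>1$ and its diameter is at most $4^{-N}$. Place these systems disjointly along one side of a fixed rectangle. Join the room $D_0$ of each system to the rectangle by a corridor that meets no other room and no passage. Put $a=1$ on the rectangle and on the corridors.

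We obtain a bounded domain $\Omega\subset\R^2$ on which \eqref{uncond} fails with $\eta=1$. Complex conjugation transforms $L$ into $L^*$. By Proposition \ref{crit} and Lemma \ref{sym}, both \eqref{R1} and \eqref{R2} fail. Hence neither $\cD(L^{\frac12})$ nor $W^{1,2}(\Omega)$ contains the other.
\end{proof}

\end{document}
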